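\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\stab}{Stab}
\DeclareMathOperator{\CAT}{CAT}

\begin{document}

\title[Negatively curved complexes and one-relator groups]{Negatively curved $2$-complexes and hyperbolic one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every hyperbolic free-by-cyclic group has a finite index subgroup which is the fundamental group of a compact, piecewise hyperbolic, locally $\CAT(-1)$ complex of dimension at most two. When the free kernel is nontrivial and finitely generated, this subgroup is also the mapping torus of an expanding graph immersion. Together with recent work on Gersten's conjecture and on virtual specialness, this shows that a one-relator group is virtually the fundamental group of such a complex exactly when it has no Baumslag--Solitar subgroups. In particular, all hyperbolic one-relator groups are virtually strictly systolic in the sense of Blufstein and Minian.
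\end{abstract}

\maketitle

\section{Introduction}

A \emph{negatively curved $2$-complex} is a finite simplicial complex of dimension at most two whose triangles are hyperbolic, and in which every cycle in a vertex link has angular length at least $2\pi$. Such a complex is locally $\CAT(-1)$. After a barycentric subdivision, its universal cover is a strictly systolic angled complex in the sense of Blufstein and Minian \cite{BM}. They introduced this more flexible notion in order to prove that one-relator groups satisfying a weak small cancellation condition are hyperbolic. It is natural to ask which hyperbolic one-relator groups can be reached by local curvature conditions of this kind. We will show that, up to finite index, all of them can. Every hyperbolic free-by-cyclic group, and consequently every hyperbolic one-relator group, is virtually the fundamental group of a negatively curved $2$-complex (Theorem \ref{main} and Corollaries \ref{fbc} and \ref{onerel}).

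Gersten's conjecture, that one-relator groups without Baumslag--Solitar subgroups are hyperbolic, was recently proved in \cite{O1}. By \cite{O2}, hyperbolic one-relator groups are virtually compact special, and hence virtually free-by-cyclic by a theorem of Kielak and Linton \cite{KL}. We use these two preprints only in Corollary \ref{onerel}. Hyperbolic free-by-cyclic groups were cubulated by Hagen and Wise \cite{HW1,HW2}, with no control on the dimension. Negatively curved models of dimension two were known under further hypotheses, for instance for uniform $C'(1/6)$ presentations \cite{Br2}, and for hyperbolic limit groups and hyperbolic graphs of free groups with cyclic edge groups \cite{Br1}. In the other direction, Brady and Crisp \cite{BC} found a hyperbolic free-by-cyclic one-relator group which has no such model, so the passage to finite index cannot be avoided.

The proof replaces the given fibration by a strictly ascending HNN splitting of a finite index subgroup. Examples of groups with splittings of both kinds appear in the work of Dowdall, Kapovich and Leininger \cite{DKL}. The semiflows of the monodromy and of its inverse do not have the same closed orbits; we deduce this from results of Coulbois and Hilion \cite{CH1,CH2}. In a finite cover we then construct a character which is positive on all closed orbits of one semiflow and vanishes on a sparse family of horseshoes of the other. Liu \cite{Liu} used virtual specialness in a related way to isolate parts of a pseudo-Anosov flow. Our character presents the cover as the mapping torus of an expanding immersion, and the horseshoes tell us how to zip overlapping cells so as to satisfy the link condition. The idea of folding cells along their overlaps comes from the construction of Gromov and Brown for small cancellation groups \cite{Br2}.

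\section{Negatively curved mapping tori}

In this section we give a criterion for the mapping torus of a graph immersion to have a negatively curved model. The order in which its cells are zipped will be prescribed by a function of the following kind.

\begin{definition}\label{gauge}
Let a group $V$ act on a simplicial tree $T$, and let $M$ be an $\F V$-module. A \emph{gauge} on $M$ over $T$ is a $V$-invariant function $r:(M\setminus\{0\})\times T\to[0,\infty)$ such that:
\begin{enumerate}
\item $r(m+m',z)\leq\max\{r(m,z),r(m',z)\}$ whenever $m,m',m+m'\neq0$;
\item each $r(m,\cdot)$ is continuous and piecewise linear on edges, and $r(m,y)<\max\{r(m,x),r(m,z)\}$ whenever $y$ is an interior point of $[x,z]$.
\end{enumerate}
\end{definition}

\begin{remark}\label{extension}
If a submodule $M'$ and the quotient $M/M'$ have gauges $r'$ and $r''$, then $M$ has a gauge. Indeed, choose a piecewise linear homeomorphism $\beta:[0,\infty)\to[0,1)$, and use $\beta\circ r'$ on $M'$ and $1+\beta\circ r''$ outside $M'$.
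\end{remark}

Let $U$ be the free group with basis $a,b$. We denote by $\Theta(a,b)$ the trivalent $U$-tree with \emph{black} vertices $uc$ and \emph{white} vertices $up$ ($u\in U$), in which $up$ is adjacent to $uc$, $uac$ and $ubc$. Let
$$M(a,b)=\F U/\F U(1+a+b).$$
An element of this module is a finite set of black vertices, modulo the relations which say that the three neighbours of a white vertex add up to zero.

\begin{lem}\label{theta}
Let $V$ act on a simplicial tree $T$, and let $U'$ be a common subgroup of $U$ and $V$. If $\Theta(a,b)$ embeds $U'$-equivariantly in $T$, then $\F V\otimes_{\F U'}M(a,b)$ has a gauge over $T$.
\end{lem}

\begin{proof}
Rescale the edges of $T$ so that the edges of $\Theta(a,b)$ have length one, and let $\delta$ be the resulting $U'$-invariant metric. Fix $z\in T$. The \emph{radius} of a finite set $A$ of black vertices is $\max_{x\in A}\delta(z,x)$. Call $A$ \emph{reduced} if no two of its elements have a common neighbour. If two of them do, adding the corresponding relation lowers the cardinality of $A$ and does not increase its radius.

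Two reduced sets $A\neq A'$ representing the same element have the same radius. To see this, write $A+A'$ as the sum of the relations at a finite set of white vertices, and let $w$ be one of these which is farthest from $z$. Two neighbours of $w$ are at distance $\delta(z,w)+1$ from $z$. They belong to $A+A'$ and realize its radius. If $A$ had larger radius than $A'$, both would belong to $A$, which is reduced.

For $m\neq0$, let $r(m,z)$ be the radius of a reduced representative. It is the least radius of any representative, which gives condition (1). It is a maximum of finitely many distance functions, which gives condition (2). On the induced module put $r(\sum v_i\otimes m_i,z)=\max_i r(m_i,v_i^{-1}z)$, where the cosets $v_iU'$ are distinct and the $m_i$ are nonzero.
\end{proof}

\begin{thm}\label{criterion}
Let $f:\Gamma\to\Gamma$ be an immersion of a finite connected graph which maps every edge to an edge-path of length at least $3$. Let $V=\pi_1\Gamma$ and $B=f_*V$. If the kernel of the augmentation $\F[V/B]\to\F$ has a gauge over $\tilde\Gamma$, then the mapping torus $Z$ of $f$ is homotopy equivalent to a negatively curved $2$-complex.
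\end{thm}

\begin{proof}
Parametrize each edge $e$ by $s\in[0,1]$. We may assume that $f$ is linear on edges. Let $m_e$ be the length of $f(e)$. Since $1<m_e-1<m_e$, there is a smooth function $w_e$ on $[0,1]$ with $w_e''>0$ which equals $\exp(\tau)$ near $\tau=0$ and $m_e\exp(\tau-1)$ near $\tau=1$. Given a small $\varepsilon>0$, put the metric
$$d\tau^2+\varepsilon^2w_e(\tau)^2ds^2$$
on the cell $e\times[0,1]$ of $Z$. Its curvature $-w_e''/w_e$ is negative, and vertical lines are geodesics.

Write $f:\Gamma_0\to\Gamma_1$ to distinguish the source from the target. For some $\eta>0$ independent of $\varepsilon$, the metric on $\Gamma_0\times[1-\eta,1]$ is the pullback of the hyperbolic metric $d\tau^2+\varepsilon^2\exp(2\tau-2)ds^2$ on $\Gamma_1\times[1-\eta,1]$. We call $1-\tau$ the \emph{depth}.

A lift of $f$ embeds $\tilde\Gamma$ as a $B$-invariant subtree of $\tilde\Gamma$. Its translates, indexed by $V/B$, will be called \emph{sheets}. If $\tilde z$ is a lift of $z\in\Gamma_1$, the points of $f^{-1}(z)$ correspond bijectively to the sheets containing $\tilde z$. For distinct $x,y\in f^{-1}(z)$ with sheets $v,w$, set $r(x,y)=r(v+w,\tilde z)$. This does not depend on the lift.

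Subdivide $\Gamma_1$, and $\Gamma_0$ accordingly, so that $\Gamma_1$ is simplicial and, over each open edge, the finitely many functions $r(x,y)$ are linear and any two of them agree everywhere or nowhere. By condition (2), none of them is constant. List their values at the vertices in increasing order, and let $i(x,y)\in\{1,\dots,q\}$ be the position of $r(x,y)$ in this list. Denote by $|\sigma|$ the parameter length of an edge $\sigma$ of $\Gamma_1$, and fix $K$ with $K-1>|\sigma|/|\sigma'|$ for all $\sigma,\sigma'$. For distinct vertices $x,y$ with $f(x)=f(y)$ put
$$d(x,y)=\varepsilon^{3/2}\bigl(K^{q+1}-K^{i(x,y)}\bigr).$$

Now we zip. For such vertices, identify the vertical lines of $x$ and $y$ at depths at most $d(x,y)$. Let $x,y$ be distinct edges over an edge $\sigma$, with endpoints $x_0,x_1$ and $y_0,y_1$. Then $x_0\neq y_0$ and $x_1\neq y_1$, since $f$ is an immersion. Let $c(x,y)$ be the geodesic across $\sigma\times[1-\eta,1]$ from depth $d(x_0,y_0)$ to depth $d(x_1,y_1)$, and identify the parts of $x\times[0,1]$ and $y\times[0,1]$ on and above $c(x,y)$.

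This is an equivalence relation. Indeed, by condition (1), two of the three depths determined by three vertices over the same vertex are equal and the third is not smaller. Likewise, two of the three geodesics determined by three edges over $\sigma$ coincide, and the third is nowhere above them. Let $Y$ be the quotient. The upward semiflow of $Z$ descends to $Y$, and its time $\eta$ map factors through $Y$. Hence $Z\to Y$ is a homotopy equivalence.

If an edge of $\Gamma$ is not in the image of $f$, it is a free edge, and we push it slightly into its cell to make it geodesic. Along the other open edges of $\Gamma_1$, the space $Y$ is a smooth surface. Thus $Y$ is made of negatively curved surfaces glued along geodesics. The link condition is clear except at the ends of the segments $c(x,y)$. At its first end, the angle between $c(x,y)$ and the upward direction is
\begin{equation}\label{angle}
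\theta(x,y)=\frac{\pi}{2}+\varepsilon^{1/2}\,\frac{K^{i(x_0,y_0)}-K^{i(x_1,y_1)}}{|\sigma|}+O(\varepsilon).
\end{equation}

Consider such an end, at depth $d$. It corresponds to a class $C$ of vertices of $\Gamma_0$ with a common image $z$. Its link has one upward direction, and one downward direction for each class of the relation $d(\cdot,\cdot)>d$ on $C$. Every edge of $\Gamma_0$ at a vertex of $C$ gives an arc of length $\pi$ from the upward direction to a downward one. Two arcs $x,y$ over the same edge of $\Gamma_1$ coincide if they have the same downward direction, and otherwise they share an initial segment of length $\theta(x,y)$. So the link is a tree with some of its leaves identified.

A simple cycle in the link passes through $k\geq1$ downward directions, which cut it into $k$ paths between leaves of this tree. A path between arcs over different edges of $\Gamma_1$ has length $2\pi$. We may therefore assume that every path has length $2\pi-2\theta(x,y)$ for some pair $x,y$ over a common edge. Then $k\neq1$, and if $k\geq3$ the cycle is longer than $2\pi$ by \eqref{angle}.

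If $k=2$, we have pairs $x,y$ over $\sigma$ and $x',y'$ over $\sigma'\neq\sigma$, where $x,x'$ have the same downward direction and so do $y,y'$. Let $v,w,v',w'$ be their sheets. Either $v=v'$ or $r(v+v',\tilde z)<r(v+w,\tilde z)$, and similarly for $w,w'$. By continuity and condition (1), the functions $r(v+w,\cdot)$ and $r(v'+w',\cdot)$ agree near $\tilde z$. By condition (2), this function cannot decrease along both $\sigma$ and $\sigma'$. Hence the index $i$ increases along at least one of the two pairs. The choice of $K$ and \eqref{angle} give $\theta(x,y)+\theta(x',y')<\pi$ for small $\varepsilon$, and the cycle is longer than $2\pi$.

Finally, rescale so that the curvature of the surfaces is at most $-1$. Triangulate $Y$ by small geodesic triangles, and replace each one by the hyperbolic triangle with the same sides. Angles do not decrease \cite[Chapter II.1]{BH}, so the link condition persists.
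\end{proof}

\section{Closed orbits in free-by-cyclic groups}\label{sorbits}

A \emph{fibration} of a group is an epimorphism onto $\Z$ whose kernel is a nontrivial finitely generated free group. A group is \emph{fibred} if it has one. In this section and the next, $G$ is a hyperbolic group with a fibration $\varphi$, and $F=\ker\varphi$. Since $G$ does not contain $\Z^2$, the monodromy has no nontrivial periodic conjugacy class.

\begin{remark}\label{euler}
Let $H$ be fibred and let $\chi:H\to\Z$ have free kernel. Then $\chi\neq0$, because $H$ is not free. The kernel has no second homology and $H$ has Euler characteristic zero, so $H_1(\ker\chi;\mathbb{Q})$ is a finitely generated torsion $\mathbb{Q}[t^{\pm1}]$-module. Hence $\ker\chi$ is finitely generated, and $\chi$ is a multiple of a fibration.
\end{remark}

\begin{lem}\label{minimal}
After replacing $G$ by some $\varphi^{-1}(k\Z)$, there is a free factor system $F_1,\dots,F_m$ of $F$ such that the monodromy preserves the conjugacy class of each $F_j$ and is fully irreducible on it, and the normalizers $H_j$ of the $F_j$ in $G$ have the following properties. Every fibred subgroup of $H_j$ has finite index in $H_j$. Every fibred subgroup of $G$ contains a finite index subgroup of a conjugate of some $H_j$.
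\end{lem}

\begin{proof}
Call a nontrivial finitely generated subgroup of $F$ \emph{periodic} if its conjugacy class is periodic under the monodromy, and \emph{minimal} if, moreover, all its periodic subgroups have finite index. The conjugates of two finitely generated subgroups intersect nontrivially in only finitely many ways, so nontrivial intersections of periodic subgroups are periodic. Inside a given periodic subgroup, one of least rank has fully irreducible monodromy. It is then minimal, because a finitely generated subgroup carrying the attracting lamination has finite index \cite[Proposition 2.4]{BFH}. Its commensurator in $F$ is also minimal.

Let $F_1,\dots,F_m$ be pairwise nonconjugate minimal subgroups, each equal to its commensurator. They form a malnormal family. Let $A$ be a factor of the Grushko decomposition of $F$ relative to this family which contains a conjugate of some $F_j$. It is periodic. Suppose that it is not itself conjugate to $F_j$. Then its canonical JSJ decomposition relative to the family has a nonelementary vertex group. By \cite[Section 4]{GL}, either a power of the monodromy acts on this vertex group by conjugation, or it is the group of a surface with boundary and a power of the monodromy preserves the boundary classes. Both cases give a periodic conjugacy class, which is impossible. So the family is a free factor system. In particular $m$ is bounded. We take it maximal, and pass to a power which fixes the class of every $F_j$.

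Let $H\leq G$ be fibred. By Remark \ref{euler}, $H\cap F$ is periodic. This gives the first property, and shows that $H\cap F$ contains a finite index subgroup of some $gF_jg^{-1}$. The conjugates of $F_j$ which meet $H\cap F$ nontrivially form finitely many orbits under $H\cap F$. Hence an element of $H\setminus F$ normalizes $gF_jg^{-1}$, which gives the second property.
\end{proof}

After passing to a further power, the monodromy and its inverse are represented by relative train track maps in which the $F_j$ are carried by disjoint invariant subgraphs, each a single exponential stratum \cite[Theorem 4.28]{FH}. Let $X^+$ and $X^-$ be the universal covers of the two mapping tori, named so that the semiflow increases $\varphi$ on $X^+$ and decreases it on $X^-$. Their edges are \emph{horizontal} (contained in the fibres) or \emph{vertical}. Let $X_j^\pm\subset X^\pm$ be the subcomplexes corresponding to $H_j$.

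A \emph{graded graph} is a directed graph with a free cocompact $G$-action and a level function $\ell$ on its vertices, such that $\ell(gx)=\ell(x)+\varphi(g)$ and all arrows change $\ell$ by $+1$, or all by $-1$. Directed paths are uniform quasigeodesics in $G$. A \emph{line} is a bi-infinite directed path. An \emph{orbit} of the graph is an element $\gamma\in G$ with $\varphi(\gamma)>0$ such that some positive power of $\gamma$ preserves a line.

Let $\Phi^\pm$ be the graded graph whose vertices are the horizontal edges of $X^\pm$, with an arrow $e\to e'$ when the time one image of $e$ crosses $e'$. Let $\Phi_j^\pm$ be the subgraph given by $X_j^\pm$. It is a graded graph for $H_j$.

\begin{lem}\label{exceptional}
There are finitely many conjugacy classes of maximal cyclic subgroups, none contained in $F$, whose nontrivial elements we call \emph{exceptional}, with the following properties. Every nontrivial element preserving a vertical line of $X^\pm$ is exceptional. A nontrivial nonexceptional element preserves at most one line of $\Phi^\pm$, and if it belongs to $H_j$, this line lies in $\Phi_j^\pm$.
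\end{lem}

\begin{proof}
We treat $\Phi^+$. Declare exceptional the elements arising from periodic vertices and from the finitely many cycles of nonexponential strata. Do the same for the maximal cyclic subgroup of any $\gamma$ with $\varphi(\gamma)>0$ for which $v\mapsto\gamma^{-1}v\gamma$ has at least three attracting fixed points in $\partial F$. These form finitely many classes by the index theorem of \cite{GJLL}.

A line preserved by a nonexceptional $\gamma$ with $\varphi(\gamma)>0$ is the itinerary of a $\gamma$-invariant flow line through the interiors of edges of an exponential stratum. Let $x$ be its point in a fixed fibre. It is fixed by the return map, which is the flow for time $\varphi(\gamma)$ followed by $\gamma^{-1}$. The tightened iterates of the edge containing $x$ form a leaf whose two ends are attracting fixed points, and both rays of this leaf cross the stratum infinitely often. Length in the stratum is expanded along the leaf, so $x$ is its only fixed point inside an edge of the stratum. A second line would thus give a different leaf, and a third attracting point. If $\gamma\in H_j$ and the line is not in $\Phi_j^+$, then the ends of the leaf are not in $\partial F_j$. Since a power of $\gamma$ has an attracting fixed point in $\partial F_j$ \cite{LL}, we again get three.
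\end{proof}

Let $\Phi^0$ be a graded graph consisting of one line for each exceptional maximal cyclic subgroup. Its orbits are the exceptional elements with $\varphi>0$.

\begin{lem}\label{powers}
Let $\Phi$ be a graded graph.
\begin{enumerate}
\item If $\varphi(\gamma)>0$ and directed paths of $\Phi$ follow arbitrarily long segments of an axis of $\gamma$ at bounded distance, then $\gamma$ is an orbit of $\Phi$.
\item Let $a,b$ be noncommuting elements with $\varphi(a),\varphi(b)>0$. For large $n$, the group $U=\langle a^n,b^n\rangle$ is free of rank two, and every orbit of $\Phi$ in $U$ is conjugate in $U$ to a positive word in $a^n,b^n$. This word involves $a^n$ only if $a$ is an orbit, and similarly for $b$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), two vertices of a long enough path differ by a power of $\gamma$. For (2), map the Cayley tree of $U$ to $G$ so that its edges follow the axes of $a$ and $b$. For large $n$ this is a quasi-isometric embedding with constants independent of $n$. So a line preserved by a power of $u\in U$ stays uniformly close to the axis of $u$ in this tree. The level is monotone along the line, which excludes negative letters for large $n$. The last claim follows from (1).
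\end{proof}

Let $T_j^\pm$ be the limit $\R$-tree of the train track map of $X_j^\pm$; see \cite{GJLL,BFH}. The group $H_j$ acts on it by homotheties. Nontrivial elements of $F_j$ are hyperbolic isometries, and every element of $H_j\setminus F_j$ has a unique fixed point in the completion. There is an equivariant map $X_j^\pm\to T_j^\pm$ which is constant on flow lines and injective on horizontal edges, and every arc of $T_j^\pm$ is a finite union of images of segments of edges.

The flow line of a point $x\in X_j^\pm$ converges to a point $\xi(x)\in\partial G$, which depends continuously on $x$. By bounded cancellation, the horizontal distance between two flow lines either stays bounded or grows at the Perron--Frobenius rate. Hence $x$ and $y$ have the same image in $T_j^\pm$ if and only if $\xi(x)=\xi(y)$.

A \emph{loop} at a vertex $e$ of $\Phi_j^\pm$ is an element $\gamma\in H_j$ with $\varphi(\gamma)>0$ for which there is a directed path from $e$ to $\gamma^{\pm1}e$. By irreducibility, every directed path starting at $e$ extends to the path of a loop. So the fixed points of the loops extending it are dense in the corresponding subarc of the image of $e$ in $T_j^\pm$. Only finitely many exceptional axes pass near $e$. It follows that the path extends to infinitely many pairwise noncommuting nonexceptional loops.

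\begin{lem}\label{asymmetry}
The graphs $\Phi_j^+$ and $\Phi_j^-$ do not have the same orbits.
\end{lem}

\begin{proof}
We use the following facts from \cite{CH1,CH2}. The dual lamination of $T_j^\pm$ contains the leaves of the train track map of $X_j^\mp$. It has a continuous equivariant map $\mathcal Q$ to the completion of $T_j^\pm$, whose image is the \emph{limit set}. Either the limit set is totally disconnected, or $T_j^\pm$ is of surface type, and in the second case $T_j^\mp$ is geometric.

Suppose that every orbit of $\Phi_j^+$ is an orbit of $\Phi_j^-$, and fix a vertex $e$ of $\Phi_j^+$. If $\gamma$ is a nonexceptional loop at $e$, a power of $\gamma$ preserves a flow line of $X_j^-$, which passes at uniformly bounded distance from $e$. The corresponding invariant leaf therefore meets a fixed compact subset of a fibre, and $\mathcal Q$ sends it to the fixed point of $\gamma$. The leaves meeting a compact subset form a compact set, and these fixed points are dense in the image of $e$. So the limit set of $T_j^+$ contains an arc, and $T_j^-$ is geometric.

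If the two graphs had the same orbits, both trees would be geometric. The monodromy of $F_j$ would then be induced by a homeomorphism of a surface with boundary \cite{Gu,HM}, and it would have a periodic conjugacy class.
\end{proof}

\begin{definition}
The subgroup $H_j$ is \emph{good} if some orbit of $\Phi_j^+$ is not an orbit of $\Phi_j^-$.
\end{definition}

\begin{remark}\label{loops}
If $H_j$ is good, then at each vertex of $\Phi_j^+$ there are infinitely many pairwise noncommuting nonexceptional loops which are not orbits of $\Phi^-$. It suffices to extend a path which follows, for long enough, a line of an orbit as in the definition, and to apply Lemmas \ref{powers}(1) and \ref{exceptional}. If $H_j$ is not good, the same holds with the signs exchanged, by Lemma \ref{asymmetry}.
\end{remark}

\begin{lem}\label{pingpong}
If $H_j$ is good, there are noncommuting nonexceptional loops $a,b$ at a vertex of $\Phi_j^+$, with $\varphi(a)=\varphi(b)$, which are not orbits of $\Phi^-$, and such that $\Theta(a^n,b^n)$ embeds equivariantly in $T_j^-$ for all large $n$.
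\end{lem}

\begin{proof}
Take noncommuting loops $a,\alpha$ as in Remark \ref{loops}. If $a$ fixed a point of $T_j^-$, a flow line would be asymptotic to its axis in $G$, and $a$ would be an orbit of $\Phi^-$. So $a$ translates an open ray $A\subset T_j^-$ which issues from its fixed point in the completion.

The stabilizer in $H_j$ of either end of $A$ is cyclic. Otherwise it would meet $F_j$ nontrivially. This is impossible for the finite end, and for the infinite end the intersection would be an infinite cyclic group normalized by $a$. Hence $A\cap\alpha A$ is compact or empty.

Let $I\subset A$ be a short arc and $b=a^N\alpha a^N$. For large $N$, the arcs $a^{-N}I$ and $\alpha a^NI$ are disjoint and coherently oriented on the geodesic from the negative end of $A$ to the positive end of $\alpha A$. So $I$ and $bI$ are disjoint and coherently oriented, and $b$ translates an open arc $A'\supset I$ in the same direction as $a$. For large $N$ the arcs $b^{\pm1}I$ miss $A$, so $A\cap A'=[c,p]$ with $c$ before $p$. By Lemma \ref{powers}(1), for large $N$ the loop $b$ is not an orbit of $\Phi^0$ or $\Phi^-$. Pass to powers so that $\varphi(a)=\varphi(b)$.

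For large $n$, the points $c,a^nc,b^nc$ lie in three different directions at $p$, and $p,a^{-n}p,b^{-n}p$ lie in three different directions at $c$. Thus the equivariant map $\Theta(a^n,b^n)\to T_j^-$ is locally injective, hence injective.
\end{proof}

We finish this section with some facts on the Bieri--Neumann--Strebel invariant \cite{BNS}. For a finitely generated group $K$, let $\Sigma^+(K)$ be the set of nonzero characters $\chi:K\to\R$ such that $\{\chi\geq0\}$ spans a connected subgraph of a Cayley graph, and let $\Sigma^-(K)=-\Sigma^+(K)$. These sets are open, and membership is unchanged by restriction to a finite index subgroup. A nonzero integral character has finitely generated kernel if and only if it belongs to both.

A finite index subgroup of $H_j$ is the mapping torus of a lift of a power of the train track map, and this lift is irreducible by Lemma \ref{minimal}. So the description of the cone of sections in \cite{DKL} applies to it, and reads as follows.

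\begin{thm}[Dowdall--Kapovich--Leininger]\label{cone}
Let $K$ have finite index in $H_j$. The component of $\Sigma^\pm(K)$ containing $\varphi$ consists of the characters which are positive on all orbits of $\Phi_j^\pm$ in $K$.
\end{thm}

In particular, a character which is nonnegative on these orbits and vanishes on one of them lies on the boundary of this component, and so is not in $\Sigma^\pm(K)$.

A \emph{height function} for $\chi$ is a real function with $h(gx)=h(x)+\chi(g)$. Let $E$ be the $\F$-vector space spanned by the horizontal edges, and define $\partial:E\to E$ by $\partial e=e+\sum_{e\to e'}e'$. This is the horizontal part of the boundary of the $2$-cell above $e$.

\begin{lem}\label{heights}
Let $K$ have finite index in $G$ and let $\chi$ be a character of $K$.
\begin{enumerate}
\item If $\chi\geq0$ on the orbits of $\Phi^+$ in $K$, there is a height function on the horizontal edges of $X^+$ which does not decrease along arrows, and is constant precisely on the arrows of lines preserved by nontrivial elements of $\ker\chi$.
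\item Suppose that $\chi>0$ on the orbits of $\Phi^0$ in $K$ and that, for some height function, every horizontal edge is congruent modulo $\partial E$ to a sum of higher edges. Then $\chi\in\Sigma^+(K)$.
\end{enumerate}
The same holds with $H_j,X_j^+$ in place of $G,X^+$, and for $X^-$ after replacing $\varphi$ by $-\varphi$.
\end{lem}

\begin{proof}
For (1), shortest path distances in the finite graph $K\backslash\Phi^+$ give a height function which does not decrease along arrows. The arrows on which it is constant form a graph with partially ordered strong components. We perturb the function along this order.

For (2), extend the height function to the vertices so that it increases along vertical edges. Let $x,y$ be vertices of height at least $s$, and take a $1$-chain with boundary $x+y$. There are finitely many orbits of edges, so the gain in height in the hypothesis is bounded below. After adding boundaries of $2$-cells, all endpoints of horizontal edges of the chain therefore have height at least $s$. If a lowest vertex of the chain had height less than $s$, it would meet only one edge of the chain, namely its outgoing vertical edge, which is impossible. So $x$ and $y$ are joined at height at least $s$.
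\end{proof}

\section{Characters of finite index subgroups}

By the theorem of Hagen and Wise \cite{HW1}, $G$ acts freely and cocompactly on a $\CAT(0)$ cube complex $\mathcal C$. The hyperplane stabilizers of their complex are free, since the stabilizer of each of their walls acts freely on the approximation of the wall, which is a tree (see \cite[Section 3]{HW1} and \cite[Section 4]{HW2}). By \cite{Ag,HgW}, quasiconvex subgroups of $G$ are closed in the profinite topology, and by \cite{Mi2} so are their finite products.

Note that a hyperplane which crosses an axis of an element $z\neq1$ has bounded projection to this axis. Otherwise, by local finiteness, a nontrivial power of $z$ would preserve it, although the axis crosses it only once.

\begin{lem}\label{quotients}
Let $P_1,\dots,P_m$ be quasiconvex subgroups of $G$, and let $z\neq1$ have no nontrivial power conjugate into any $P_i$. Then there are finite quotients of $G$ in which the images of the $P_i$ have bounded order, while the image of $z$ has arbitrarily large order.
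\end{lem}

\begin{proof}
Let $D_i$ be a connected $P_i$-invariant cocompact subcomplex of $\mathcal C$ which contains a translate of every cube. The translates of the $D_i$ have uniformly bounded projections to an axis $A$ of $z$, for otherwise a power of $z$ would be conjugate into some $P_i$. Let $W$ be a hyperplane crossing $A$. For large $d$, no translate of any $D_i$ meets both $W$ and $W'=z^dW$.

The set of $g$ such that some translate of some $D_i$ meets both $W$ and $gW'$ is a finite union of sets $\stab(W)g_1P_ig_2\stab(W')$. The set of $g$ such that $gW$ crosses $A$ and is not in $\langle z\rangle W$ is a finite union of sets $\langle z\rangle g_3\stab(W)$. Both are closed and miss the identity, so they miss a finite index normal subgroup $G_1$.

No translate of $D_i$, and in particular no cube, meets both families $G_1W$ and $G_1W'$. Recording the crossings of a path with these two families defines a homomorphism $G_1\to\Z/2*\Z/2$. The intersection of $G_1$ with any conjugate of $P_i$ has image of order at most two. The hyperplanes of the two families which cross $A$ are the $z^{qk}W$ and the $z^{d+qk}W$ ($k\in\Z$), for some $q\geq 1$. They alternate along $A$, so a power of $z$ has image of infinite order. Now compose with the maps onto finite dihedral groups, and take the normal cores in $G$ of the kernels.
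\end{proof}

The main result of this section is the following.

\begin{prop}\label{bump}
For each $j$, let $a_j,b_j\in H_j$ be noncommuting elements and put $U_j=\langle a_j^n,b_j^n\rangle$. If $n$ is large, then for every $D$ there are a finite index subgroup $G'\leq G$ and a $G'$-invariant set $\U$ of cosets $gU_j$ such that:
\begin{enumerate}
\item the members of $\U$ are more than $D$ apart, and each coset of $H_j$ contains a coset of $U_j$ which belongs to $\U$;
\item for any characters $\alpha_j:U_j\to\Z$ there is $\hat\alpha:G'\to\Z$ with $\hat\alpha(gug^{-1})=\alpha_j(u)$ whenever $gU_j\in\U$, $u\in U_j$ and $gug^{-1}\in G'$;
\item if $\hat\varphi$ is obtained in this way from the restrictions of $\varphi$, then $\omega=\varphi-\hat\varphi$ is positive on every orbit of $\Phi^+$, $\Phi^-$ or $\Phi^0$ in $G'$, except for those with a nontrivial power in $gU_jg^{-1}$ for some $gU_j\in\U$.
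\end{enumerate}
\end{prop}

\begin{proof}
The construction depends on a large number $R$, which will be chosen last.

We first fix $j$ and omit it from the notation. Map the Cayley tree $\tau$ of $U$ equivariantly to $\mathcal C$, so that each edge runs along a translate of the axis of $a$ or $b$, except for two end pieces of bounded length. For large $n$ this is a quasi-isometric embedding with constants independent of $n$. Take fixed hyperplanes crossing the axes of $a$ and $b$, and translate them by $a^{\lfloor n/2\rfloor}$ and $b^{\lfloor n/2\rfloor}$. We get hyperplanes $W_a,W_b$ which cross the two edges at points $p_a,p_b$ near their midpoints.

By residual finiteness there is a finite index subgroup $S_a\leq\stab(W_a)$ which preserves the sides of $W_a$, and whose nontrivial elements move $p_a$ by more than $R$. Choose $S_b$ likewise. The free group $P=U*S_a*S_b$ acts on a tree of spaces $Y$, made of copies of $\tau$, $W_a$ and $W_b$ indexed by $P/U$, $P/S_a$ and $P/S_b$, and glued at the translates of $p_a$ and $p_b$.

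A geodesic of $Y$ maps to a concatenation of uniform quasigeodesics in $\mathcal C$. The inner pieces are long, and the Gromov products at the junctions are bounded independently of $n$ and $R$, because the hyperplanes have bounded projections to the axes. Hence $Y\to\mathcal C$ is a quasi-isometric embedding with constants independent of $n$ and $R$. In particular $P$ embeds in $G$ as a quasiconvex subgroup. Moreover, distinct hyperplanes of $Y$ have distinct images, and the images of a hyperplane and a tree of $Y$ meet only at their gluing point, if they have one.

Now we place translates of the images $Y_j$ far apart. The set of $g$ with $d(Y_i,gY_j)\leq R$ is a finite union of double cosets $P_igP_j$. Since $P_j$ is closed, there is a finite index normal subgroup in which $d(Y_j,gY_j)\leq R$ implies $g\in P_j$, for every $j$. The $P_i$ are free and $H_j$ is not virtually free, so every conjugate of $P_i$ meets $H_j$ in a subgroup of infinite index. By \cite[Proposition 1]{Mi1}, it follows that $H_j$ contains a nontrivial element with no nontrivial power conjugate into any $P_i$. Lemma \ref{quotients} then gives smaller finite index normal subgroups $G'$ such that the images of the $P_i$ in $G/G'$ have bounded order, while those of all the $H_j$ are arbitrarily large.

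Consider the graph on the pairs $(j,g)$ with $g\in G/G'$, where $(i,g)$ and $(j,g')$ are adjacent if $d(G'gY_i,G'g'Y_j)\leq R$. Its degree is bounded independently of $G'$. Partition its vertices according to $j$ and to the cosets of the image of $H_j$. By Haxell's theorem \cite{Hax}, once each part is at least twice as large as the maximal degree, there is an independent set meeting every part. We obtain a $G'$-invariant family of translates $gY_j$, indexed by cosets $gP_j$, which are more than $R$ apart, and such that each coset of $H_j$ contains one of these $g$. Call their trees and hyperplanes \emph{selected}, and let $\U$ be the set of cosets corresponding to the selected trees. Then (1) holds for large $R$.

Give each selected copy of $W_{a_j}$ the weight $\alpha_j(a_j^n)$, and coorient it in the direction of $a_j$. Do the same for $b_j$. Fix a vertex $o\in\mathcal C$, and let $\hat\alpha(g)$ be the signed sum of the weights of the selected hyperplanes separating $o$ from $go$. This is a homomorphism on $G'$, and evaluating it along a selected tree gives (2).

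It remains to prove (3). Identify $G$ with $Go$, and put $h(g)=\varphi(g)-\hat\varphi(g)$ for all $g\in G$. This is a height function for $\omega$. It is Lipschitz, and its oscillation on a bounded neighbourhood of a selected tree is bounded. Here and below, constants may depend on $n$, but not on $R$ or on the number $L$ introduced next. A line of one of the three graded graphs gives a sequence $x_k\in G$ with bounded steps and $\varphi(x_k)=k$. Suppose that it is preserved by $\gamma\in G'$, with $\varphi(\gamma)>0$.

Let $L$ be large and $R$ much larger. If $L$ consecutive steps of the sequence cross two selected hyperplanes, these hyperplanes are glued to the same selected tree. By the Morse lemma, one of these steps then lies within a constant distance $D_0$ of the tree. Call $k$ \emph{near} if $x_k$ is within $D_0$ of a selected tree. If $k<k'$ and no time strictly between them is near, it follows that
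$$h(x_{k'})-h(x_k)\geq(k'-k)\Bigl(1-\frac{C}{L}\Bigr)-C$$
for a constant $C$. This is at least $L/2$ when $k'-k>L$ and $L$ is large. On the other hand, a run of near times with gaps at most $L$ stays close to a single selected tree, so $h$ changes by a bounded amount from its beginning to its end. Summing over a period, we get $\omega(\gamma)>0$ unless the whole sequence is a single run. In that case $\gamma$ preserves the corresponding tree, and belongs to $gU_jg^{-1}$ with $gU_j\in\U$.
\end{proof}

\section{Negative curvature of one-relator groups}

The main result of this section is the following. Its consequences for one-relator groups are given after the proof.

\begin{thm}\label{main}
Let $G$ be a hyperbolic group with a fibration. Then $G$ has a finite index subgroup which is the fundamental group both of the mapping torus of an expanding graph immersion and of a negatively curved $2$-complex.
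\end{thm}

We will apply Proposition \ref{bump} twice, in the following setting. For each $j$ we choose a sign, a vertex $e_j$ of $\Phi_j^\pm$, and noncommuting nonexceptional loops $a_j,b_j$ at $e_j$ with $\varphi(a_j)=\varphi(b_j)$. We take $n$ large enough for Lemma \ref{powers}(2) to apply to $\Phi^+$, $\Phi^-$ and $\Phi^0$. Then $U_j$ contains no exceptional elements. The \emph{horseshoe} $\Upsilon_j\subset\Phi_j^\pm$ is the union of the $U_j$-translates of the two paths from $e_j$ to $a_j^{\pm n}e_j$ and $b_j^{\pm n}e_j$. We take $D$ so large that the horseshoes $g\Upsilon_j$, for $gU_j\in\U$, are pairwise disjoint.

\begin{lem}\label{horseshoe}
For the chosen sign, every line of $\Phi^\pm$ preserved by a nontrivial element of $U_j$ lies in $\Upsilon_j$. The two defining paths are the only directed paths of length $n\varphi(a_j)$ in $\Upsilon_j$ which start at $e_j$.
\end{lem}

\begin{proof}
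Positive words in $a_j^n,b_j^n$ preserve lines in $\Upsilon_j$, so the first claim follows from Lemmas \ref{powers}(2) and \ref{exceptional}. A path as in the second claim ends at $u^{\pm1}e_j$ for some $u\in U_j$ with $\varphi(u)=n\varphi(a_j)$. Then $u$ is an orbit, so it is conjugate in $U_j$ to a generator, say $u=sa_j^ns^{-1}$. By uniqueness, its line is the $s$-translate of the line of $a_j^n$. Since this line contains $e_j$, we have $s\in\langle a_j^n\rangle$.
\end{proof}

The first application changes the fibration.

\begin{prop}\label{good}
Some finite index subgroup of $G$ has a fibration for which all the subgroups $H_j$ are good.
\end{prop}

\begin{proof}
We choose the loops using Remark \ref{loops}. If $H_j$ is good, let $a_j,b_j$ be loops of $\Phi_j^+$ which are not orbits of $\Phi^-$. If $H_j$ is not good, let $a_j,b_j$ be loops of $\Phi_j^-$ such that $a_j$ is an orbit of $\Phi^+$ and $b_j$ is not. Let $G'$ and $\omega$ be given by Proposition \ref{bump}. Let $\chi=\hat\alpha$, where $\alpha_j=0$ if $H_j$ is good, and $\alpha_j$ is the exponent sum of $b_j^n$ otherwise. Put $\omega_*=\omega-\varepsilon\chi$ for a small rational $\varepsilon>0$. It is positive on the orbits of $\Phi^0$. In what follows, $K$ is any of the groups $G'\cap gH_jg^{-1}$. These form finitely many conjugacy classes in $G'$.

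On each simple cycle of $G'\backslash\Phi^+$, either $\omega>0$ or $\omega=\chi=0$, by Lemma \ref{powers}(2). So $\omega_*\geq0$ on the orbits of $\Phi^+$. By Lemma \ref{heights}, $\omega_*+s\varphi\in\Sigma^+(G')$ for all $s>0$. Each $K$ contains a conjugate of a power of $a_j$ on which $\omega_*$ vanishes, so $\omega_*\notin\Sigma^+(K)$ by Theorem \ref{cone}.

We claim that $\omega_*$ belongs to $\Sigma^-(G')$ and to every $\Sigma^-(K)$. By Lemmas \ref{heights}(1) and \ref{horseshoe}, there is a height function $h$ for $-\omega$ on $\Phi^-$ which is constant on each horseshoe $g\Upsilon_j\subset\Phi^-$ and increases along all other arrows. For $u\in U_j$, Lemma \ref{horseshoe} shows that
$$gue_j+gua_j^{-n}e_j+gub_j^{-n}e_j$$
is congruent modulo $\partial E$ to a sum of higher edges. Take a height function $h'$ for $\chi$ such that $h'(gue_j)-\alpha_j(u)$ is constant on each horseshoe. Then $gub_j^{-n}e_j$ is the unique lowest term of this relation with respect to $h+\varepsilon h'$. An edge of a horseshoe which is not of the form $gue_j$ is congruent to a sum of edges of that form and of edges with larger $h$. We choose $h'$ sufficiently negative on representatives of the orbits of such edges. For small $\varepsilon$, the function $h+\varepsilon h'$ then satisfies the hypothesis of Lemma \ref{heights}(2), on $X^-$ and on each $gX_j^-$. This proves the claim.

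By openness, there is a rational $s>0$ such that the segment from $\omega_*$ to $\omega_1=\omega_*+s\varphi$ lies in $\Sigma^-(G')$ and in every $\Sigma^-(K)$. The kernel of $\omega_1$ is finitely generated, and hence free \cite[Theorem 2.6 and Remark 2.7]{GMSW}. So a positive multiple of $\omega_1$ is a fibration. Apply Section \ref{sorbits} to it, and let $H$ be one of the subgroups given by Lemma \ref{minimal}. By that lemma, $H$ is commensurable with some $K$. Thus $\omega_*$ and $\omega_1$ lie in the same component of $\Sigma^-(H)$, while $\omega_*\notin\Sigma^+(H)$. By Theorem \ref{cone} for the new fibration, $\omega_*$ is positive on all orbits of the new graph $\Phi^-$ of $H$, but not on all orbits of its new graph $\Phi^+$. Hence $H$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{good} we may assume that every $H_j$ is good. Choose $a_j,b_j$ by Lemma \ref{pingpong}, and let $G'$, $\U$ and $\omega$ be given by Proposition \ref{bump}. Rescale $\omega$ so that it maps onto $\Z$. Let $N=\ker\omega$, and choose $t\in G'$ with $\omega(t)=1$. The groups $U_j$ contain no orbits of $\Phi^-$ or $\Phi^0$. So $\omega$ is positive on all these orbits, and $\omega\in\Sigma^-(G')$ by Lemma \ref{heights}.

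\medskip
\textbf{Step 1: superlevel sets.} Put $X=X^+$. Take a height function $h$ for $\omega$ on the horizontal edges which is constant on each horseshoe $g\Upsilon_j$ and increases along all other arrows. Extend it to the vertices so that it increases along vertical edges, and each vertex is higher than the horizontal edges at it. Give each vertical edge the height of its initial vertex, and each $2$-cell the height of its initial horizontal edge. The cells of height at least $s$ form an $N$-invariant subcomplex $X_s$, with $tX_s=X_{s+1}$.

Let $-\infty\leq s<s'$, with $X_{-\infty}=X$, and take homology with coefficients in $\F$. In the chain complex of $(X_s,X_{s'})$, the vertices and vertical edges span an acyclic subcomplex. The quotient is the map induced by $\partial$ on the span of the horizontal edges with heights in $[s,s')$. This map is injective, as one sees by looking at an edge of least level in a chain. So $H_2(X_s,X_{s'})=0$, and $H_1(X_s,X_{s'})$ is its cokernel. Since $X$ is contractible, every $X_s$ has $H_1(X_s)=0$. Therefore
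\begin{equation}\label{module}
H_1(X_s,X_{s'})=\ker\bigl(H_0(X_{s'})\to H_0(X_s)\bigr).
\end{equation}

For finite $s$, filter this module by the finitely many heights in $[s,s')$. By the same injectivity, the successive quotients are the cokernels computed at a single height, where only the arrows of horseshoes remain. An edge outside the horseshoes contributes nothing. By Lemma \ref{horseshoe}, each horseshoe contributes a copy of $M(a_j^n,b_j^n)$. All of this splits as a direct sum over the components of $X_s$.

Every component of $X_s$ contains a vertical ray. The infinite cyclic cover $N\backslash X$ of $G'\backslash X$ has only one end with $h\to+\infty$. Hence $N$ acts transitively on the components of $X_s$.

\medskip
\textbf{Step 2: the splitting.} Let $S\subset N$ be a finite set which, together with $t$, generates $G'$. Since $\{\omega\leq0\}$ is connected, $N$ is generated by the sets $t^{-i}St^i$ with $i\geq0$. So, for large $l$, the group $V_0=\langle t^{-i}St^i:0\leq i\leq l\rangle$ satisfies $tV_0t^{-1}\leq V_0$ and $N=\bigcup_i t^{-i}V_0t^i$.

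Choose $s$ so low that a component $C$ of $X_s$ contains a base vertex and its translates by $t$ and by the generators of $V_0$. Let $V$ be the stabilizer of $C$ in $N$. Then $V_0\leq V$, $tC\subset C$ and $tVt^{-1}\leq V$, so $G'$ is an ascending HNN extension of $V$.

There is an integer $l'$ such that every element of $V$ is joined to the identity inside $\{\omega\geq-l'\}$. It follows that $t^{l'}Vt^{-l'}\leq V_0$. The group $V$ acts transitively on the components of $C\cap X_{s+1}$, with stabilizer $tVt^{-1}$, and it has finitely many orbits on the remaining cells of $C$. So $V$ is generated by $tVt^{-1}$ and a finite set. Iterating, it is generated by $V_0$ and a finite set, and hence is finitely generated. Finally, a finitely generated base group of an ascending HNN splitting of a fibred group is free \cite[Theorem 2.6 and Remark 2.7]{GMSW}.

\medskip
\textbf{Step 3: the immersion.} We claim that no positive power of the endomorphism $v\mapsto tvt^{-1}$ maps a nontrivial finitely generated subgroup of $V$ onto a $V$-conjugate of itself. Otherwise $G'$ has a fibred subgroup on which $\omega$ has free kernel. By Lemma \ref{minimal} and Remark \ref{euler}, $\omega$ is then a nonzero multiple of a fibration on a finite index subgroup of some $K=G'\cap gH_jg^{-1}$. But $gH_j$ contains a member of $\U$, so $\omega$ vanishes on an orbit of $g\Phi_j^+$, and $\omega\notin\Sigma^+(K)$ by Theorem \ref{cone}. This proves the claim.

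Mutanguha \cite{Mu} proved that an injective endomorphism of a finitely generated free group with no nontrivial fixed free factor system is represented by an expanding graph immersion. So, for some $k\geq1$, conjugation by $t^k$ is represented by an immersion $f:\Gamma\to\Gamma$ with $\pi_1\Gamma=V$, which is linear on edges and maps each edge to a path of length at least $3$. Its mapping torus $Z$ has fundamental group $G''=\omega^{-1}(k\Z)$.

Let $B=t^kVt^{-k}$. The components of $C\cap X_{s+k}$ form the $V$-set $V/B$. By \eqref{module}, the kernel of $\F[V/B]\to\F$ has a finite filtration whose quotients are induced modules $\F V\otimes_{\F U'}M(ga_j^ng^{-1},gb_j^ng^{-1})$. Here $gU_j\in\U$, the horseshoe $g\Upsilon_j$ lies in $C$, and $U'=G'\cap gU_jg^{-1}\leq V$ is its stabilizer. By Lemma \ref{theta}, Remark \ref{extension} and Theorem \ref{criterion}, it remains to show that $\Theta=\Theta(ga_j^ng^{-1},gb_j^ng^{-1})$ embeds $U'$-equivariantly in $\tilde\Gamma$.

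\medskip
\textbf{Step 4: comparison of trees.} By Lemma \ref{pingpong}, $\Theta$ is a subtree of $T=gT_j^-$. In $\tilde Z$, the semiflow gives $V$-equivariant embeddings of fibres $\tilde\Gamma=\tilde\Gamma_0\to\tilde\Gamma_1\to\cdots$, each of which multiplies distances by at least $3$. Normalize the height on $\tilde Z$ so that $\tilde\Gamma_i$ has height $-i$. It is a height function for $\omega/k$.

Choose a continuous $G''$-equivariant map $X^-\to\tilde Z$. Since $\omega$ is positive on the orbits of $\Phi^-$, the height decreases at a definite rate, up to a bounded error, along the images of flow lines. For $x$ in a given compact subset of $gX_j^-$ and large $i$, let $x^i$ be the first point of height $-i$ on the image of the flow line of $x$. It is joined to $\tilde\Gamma_0$ at height at least $-i$, so it belongs to $\tilde\Gamma_i$.

In the rest of the proof, bounded means bounded independently of $i$. For points of $\tilde\Gamma_i$, it makes no difference whether this refers to the distance in $\tilde Z$ or in $\tilde\Gamma_i$. The point $x^{i+1}$ is at bounded distance from the image of $x^i$. For each $i$, the map $x\mapsto x^i$ has bounded jumps. Any sequence $m^i\in\tilde\Gamma_i$ with bounded steps is a quasigeodesic, and it stays at bounded distance from $x^i$ if and only if it converges to $\xi(x)$. In particular, up to bounded error, $x^i$ depends only on the image of $x$ in $T$, and we use the same notation for points of $T$.

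We show that, if $y\in[x,z]$ in $T$, then $y^i$ is at bounded distance from $[x^i,z^i]$. Let $m^i$ be the median of $x^i,y^i,z^i$. The embeddings preserve medians, so this sequence has bounded steps and converges to some $\mu\in\partial G$. The arc $[x,z]$ is the image of finitely many segments of edges. Since the jumps are bounded, there are points $p_i$ and $q_i$ of these segments, lying over $[x,y]$ and $[y,z]$, such that $p_i^i$ and $q_i^i$ are at bounded distance from $m^i$. Then $\xi(p_i)$ and $\xi(q_i)$ converge to $\mu$. So limit points $p$ and $q$ of the two sequences satisfy $\xi(p)=\xi(q)=\mu$. They have the same image in $T$, which must be $y$. Hence $m^i$ is at bounded distance from $y^i$.

Now let $y$ be a vertex of $\Theta$. It lies in $[w^{-1}y,wy]$ for some nontrivial $w\in U'$. So $y^i$ is at bounded distance from $[w^{-1}y^i,wy^i]$, and hence from the axis of $w$ in $\tilde\Gamma_i$. This axis is the image of the axis of $w$ in $\tilde\Gamma_0$. Choose $u_i\in\tilde\Gamma_0$ whose image in $\tilde\Gamma_i$ is at bounded distance from $y^i$. Then $d(u_i,u_{i+1})=O(3^{-i})$. The limit $u(y)$ of this sequence is the unique point of $\tilde\Gamma_0$ whose flow line converges to $\xi(y)$.

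The map $u$ is therefore injective and $U'$-equivariant. If $y\in[x,z]$, then $u(y)$ is at distance $O(3^{-i})$ from $[u(x),u(z)]$ for all $i$, and so it lies on this segment. Thus $u$ extends to an equivariant embedding of $\Theta$ in $\tilde\Gamma$.
\end{proof}

In the next statement the free kernel may have infinite rank.

\begin{cor}\label{fbc}
Every hyperbolic group which is virtually free-by-cyclic is virtually the fundamental group of a negatively curved $2$-complex.
\end{cor}

\begin{proof}
This is clear for virtually free groups. Otherwise a finite index subgroup embeds in a hyperbolic fibred group, by a theorem of Linton \cite{Lin} (see \cite{KL} for the virtually compact special case). By Theorem \ref{main}, a smaller finite index subgroup embeds in the fundamental group of a negatively curved $2$-complex. The link condition passes to covers and subcomplexes. So, by the tower argument of \cite[II.5.27]{BH}, this finitely presented subgroup is itself the fundamental group of a negatively curved $2$-complex.
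\end{proof}

\begin{cor}\label{onerel}
For a finitely generated one-relator group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ has no Baumslag--Solitar subgroups.
\item $G$ is hyperbolic.
\item $G$ is virtually the fundamental group of a negatively curved $2$-complex.
\item $G$ is virtually strictly systolic.
\end{enumerate}
\end{cor}

\begin{proof}
The equivalence of (1) and (2) is Gersten's conjecture \cite{O1}. A hyperbolic one-relator group is virtually free-by-cyclic by \cite{O2,KL}, so (2) implies (3) by Corollary \ref{fbc}. In the barycentric subdivision of a negatively curved $2$-complex, the vertex links have no cycles of length less than four. So the $3$-flag condition and the weak triangle inequality of \cite{BM} hold vacuously, and the hyperbolic angles make the universal cover a strictly systolic angled complex. Thus (3) implies (4). Finally, (4) implies (2) by \cite{BM}.
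\end{proof}

For one-relator groups with torsion or with negative immersions, the results of \cite{KL} suffice to obtain (3) and (4), and \cite{O1,O2} are not needed.

\begin{example}
The hyperbolic group $\langle a,b\mid aba^2=b^2\rangle$ is free-by-cyclic. Brady and Crisp \cite{BC} showed that its $\CAT(-1)$ dimension is three. They also used it to construct a hyperbolic group $F_6\rtimes\Z$ which does not act properly on any proper $\CAT(0)$ space of dimension two. By Theorem \ref{main}, both groups have finite index subgroups of $\CAT(-1)$ dimension two.
\end{example}

\end{document}
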